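\documentclass[10pt, reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Nonlinear instability of the flat Bianchi III spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The flat Bianchi III spacetimes are expanding vacuum solutions on the product of a closed hyperbolic surface with a circle. Choquet-Bruhat and Moncrief proved a future stability theorem for perturbations invariant under rotations of the circle, and asked whether this symmetry can be dropped. This paper shows that without it the solutions are unstable. Every flat Bianchi III spacetime has smooth vacuum perturbations of arbitrarily small size $\epsilon$ which in no gauge stay close to the family of flat solutions up to time $\exp(s/\epsilon^2)$. The constant $s$ is read off from the late-time asymptotics of the linearized solution. The cause is the mutual attraction of gravitational waves travelling in opposite directions around the circle.
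\end{abstract}

\section{Introduction}

A basic question about a cosmological solution of the Einstein equations is whether it describes the far future of the solutions which start near it. For spatially closed vacuum spacetimes the answer is expected to depend on the topology. In the picture proposed by Fischer and Moncrief \cite{fm} and Anderson \cite{anderson}, rescaling by proper time leaves the hyperbolic pieces of the spatial manifold with positive volume while the other pieces collapse. The case without collapse is represented by the Milne model, whose future stability was proved by Andersson and Moncrief \cite{am}.

The simplest model of collapse along circles is the Bianchi III form of flat spacetime,
\begin{equation}\label{flat}
-dt^2+t^2\gamma+\lambda^2d\theta^2 .
\end{equation}
Here $\gamma$ is a metric of curvature $-1$ on a closed surface $\Sigma$, $\theta$ is a periodic coordinate and $\lambda>0$ is a constant. Choquet-Bruhat and Moncrief \cite{cbm} proved future global existence and decay for small polarized perturbations which are independent of $\theta$, under a condition on $\gamma$. An unpolarized version is in \cite{cb}. The introduction of \cite{cbm} asks whether the symmetry assumption can be removed.

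The information available on this question is indirect. The linearized equations were separated into modes in \cite{tmy}. With the normalization used in \cite{tanimoto} some modes count as growing, but their curvature in an orthonormal frame decays, as will be seen below. On nontrivial circle bundles Ringstr\"om \cite{ringstrom} showed that the fibres of a general homogeneous solution grow like $(\log t)^{1/2}$. This suggests allowing the parameters in \eqref{flat} to drift. With one more large dimension, the product of Minkowski space with a circle is stable without symmetry \cite{hsw}.

It is shown here that \eqref{flat} is nonlinearly unstable, even when $\gamma$ and $\lambda$ may drift and the gauge is arbitrary. At late times the $\theta$-dependent part of a linearized perturbation consists of waves running around the circle, with an energy density $t^{-2}\mu(x)$, $x\in\Sigma$. Let $\bar\mu$ be the mean of $\mu$. For perturbations of size $\epsilon$ which are symmetric under $\theta\mapsto-\theta$, closeness to the family \eqref{flat} cannot last beyond a time $T$ with
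\[
\epsilon^2\log T\approx\frac1{2(\max\mu-\bar\mu)} .
\]
The mechanism resembles the Jeans instability. Antiparallel beams of radiation attract each other \cite{tep}, and in two expanding space dimensions this attraction is not integrable in time. The waves also stretch the circle, which weakens the attraction. The stretching is governed by $\bar\mu$ and the focusing by $\mu$, so that focusing prevails where $\mu>\bar\mu$.

The proof is by contradiction and rests on averaging over the circle. The effective energy-momentum tensor which appears is that of Isaacson \cite{isaacson}. Its positivity and the absence of resonant interactions are known features of high-frequency limits \cite{cb69,burnett,gw,hl1,gt,hl2}. What is needed here are versions with a rate, valid in an arbitrary gauge and for exponentially long times.

Notation is fixed in Sect.~\ref{prelim}. In Sect.~\ref{linear} the function $\mu$ is constructed and the results are stated (Theorems \ref{main} and \ref{unstable}). Sect.~\ref{waves} contains two estimates in flat space. They are used in Sect.~\ref{average} to find the equation of the averaged metric and in Sect.~\ref{conserve} to show that the wave energy is conserved in tubes. The proof is completed in Sect.~\ref{focus}.

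\section{Preliminaries}\label{prelim}

Let $\Sigma$ be a closed oriented surface of genus at least two, let $S^1=\mathbb R/(2\pi/\omega)\mathbb Z$ and put $M=\Sigma\times S^1$. Write $X=\partial_\theta$ and let $R$ be the reflection $\theta\mapsto-\theta$. The average of a tensor field $f$ under the flow of $X$ is denoted by $\av f$. By $\partial_\theta^{-1}f$ is meant the field of average zero whose Lie derivative along $X$ is $f-\av f$.

The metrics \eqref{flat} are called flat models. The background $\bar g$ is the one with $\gamma=\gamma_0$ and $\lambda=1$. This is no restriction, since $\gamma_0$ and $\omega$ are arbitrary. The area element of $\gamma_0$ is $dA_0$. The total area $|\Sigma|$ is the same for all hyperbolic metrics.

A smooth Lorentz metric $g$ on $[1,T_*]\times M$ will be called \emph{$\delta$-close to the flat family} if for every $T\in[1,T_*]$ there is a flat model $g_T$, with parameters $\gamma_T$ and $\lambda_T$, such that on the slab $\{T/2\le t\le2T\}$
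\begin{equation}\label{close}
\begin{gathered}
|g-g_T|\le\delta,\qquad |\nabla^jg|\le\delta T^{-1}\quad(1\le j\le20),\\
|\nabla^j\av g|\le\delta T^{-2}\quad(2\le j\le20).
\end{gathered}
\end{equation}
Here $\nabla$ is the connection of $g_T$ and the norms are those of $g_T+2dt^2$. No gauge condition is imposed, and the parameters are not required to stay in a compact set. The rate $T^{-1}$ is that of the linear waves found in the next section. The rate $T^{-2}$ is the scale-invariant one for curvature, and it is asked only of the average. Stability would mean that, for every $\delta$, all sufficiently small perturbations have developments which are $\delta$-close for all time in some coordinates.

A Weyl field $U$ is a tensor field with the algebraic symmetries of the Weyl tensor. Its Bel--Robinson tensor is normalized as
\[
Q[U]_{abcd}=\tfrac12\big(U_{aecf}U_b{}^e{}_d{}^f+{}^*U_{aecf}{}^*U_b{}^e{}_d{}^f\big).
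\]
The following facts can be found in Chapter 7 of \cite{ck}. The tensor $Q$ is symmetric and trace-free, and $\dv Q=U*\dv U$, where $*$ denotes a linear combination of contractions. Let $E$ and $B$ be the electric and magnetic parts of $U$ for a unit timelike vector $n$, and put $\Psi=E+iB$. Then $Q$ is a Hermitian form in $\Psi$, with $Q(n,n,n,n)=\frac12|\Psi|^2$. The equation $\dv U=0$ consists of a symmetric hyperbolic system for $\Psi$ and a constraint on its spatial divergence. It is satisfied by the curvature tensor $W$ of a vacuum metric.

Suppose that $Y$ is timelike, orthogonal to $X$ and of the same length as $X$, this length being comparable to one. Split $\Psi$ into components $\Psi_j$ of spin $j=-2,\dots,2$ about $X$ and put
\[
e=Q(Y,Y,Y,Y),\qquad e_\perp=e-Q(Y,Y,X,X).
\]
The five components of $Q$ formed with the null vectors $Y\pm X$ are positive multiples of the $|\Psi_j|^2$. Hence $e_\perp$ is comparable to $\sum_{|j|\le1}|\Psi_j|^2$. A product $\Psi_j\bar\Psi_{j'}$ with $|j-j'|\in\{1,2\}$ has a factor of spin at most one. It follows that for unit vectors $w,w'$ orthogonal to $X$ and $Y$
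\begin{equation}\label{null}
\begin{gathered}
|Q(X,X,X,X)-e|\le Ce_\perp,\\
|Q(Y,Y,Y,w)|+|Q(Y,Y,w,w')|\le C\sqrt{ee_\perp}.
\end{gathered}
\end{equation}

Weyl fields for nearby metrics $g_0$ and $g=g_0+h$ are compared using $A=(g_0^{-1}g)^{-1/2}$, which satisfies $g(A\cdot,A\cdot)=g_0$. If $W$ is a Weyl field for $g$, then $U=A^*W=W(A\cdot,A\cdot,A\cdot,A\cdot)$ is one for $g_0$, and
\begin{equation}\label{compare}
A^*\dv_gW=\dv_{g_0}U-\mathcal B(h,U)+O(|h|_1^2|U|_1).
\end{equation}
Here $|\cdot|_1$ includes first derivatives, and $\mathcal B(h,U)=h*\nabla U+\nabla h*U$ is a universal bilinear expression.

\section{Late-time asymptotics for the linearized equations}\label{linear}

On a flat model let $D$ be the connection which is the Levi-Civita connection on each slice, and for which $\partial_t$ is parallel and the obvious orthonormal frames are parallel in time. Let $D_0,\dots,D_3$ be the derivatives along such a frame, with $D_1,D_2$ tangent to $\Sigma$. The evolution part of $\dv U=0$ reads
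\begin{equation}\label{bianchi}
D_0\Psi=\sum_{i=1}^3\mathsf A^iD_i\Psi-t^{-1}\mathsf B\Psi .
\end{equation}
The $\mathsf A^i$ are Hermitian and parallel, while $\mathsf B$ preserves spin and is the identity on $\Psi_{\pm2}$. With $Y=\partial_t$ and $\lambda=1$ the associated energy identity is
\begin{equation}\label{flatenergy}
\frac d{dt}\int_Me=-\frac3t\int_Me_\perp\le0 ,
\end{equation}
the integrals being taken with the induced volume element.

\begin{lemma}\label{asymptotics}
Let $\dot W$ be a smooth solution of $\dv\dot W=0$ on the background and let $\dot V=\partial_\theta^{-1}\dot W$. Then $\dot W$ and its derivatives are $O(t^{-1})$. The components of $\dot V$ satisfy
\[
\Psi_{\pm2}=t^{-1}f_\pm(x,t\mp\theta)+O(t^{-2}),\qquad\Psi_j=O(t^{-2})\quad(|j|\le1)
\]
for smooth $f_\pm$. In particular $t^2\av{e[\dot V]}$ converges uniformly to a smooth function $\mu\ge0$ on $\Sigma$.
\end{lemma}

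\begin{proof}
The operator which acts on $\Psi_j$ as $\Delta_{\gamma_0}+j^2$ commutes with the spin raising and lowering derivatives on a surface of curvature $-1$. It therefore commutes with \eqref{bianchi}, as does $\partial_\theta$. Apply \eqref{flatenergy} after commuting with powers of these operators. The result is that $t\Psi$ is bounded in $C^\infty(M)$, both for $\dot W$ and for $\dot V$.

The constraint expresses $\partial_\theta\Psi_j$, $|j|\le1$, in terms of $D_1\Psi$, $D_2\Psi$ and $t^{-1}\Psi$, all of which are $O(t^{-2})$. For $\dot V$ the operator $\partial_\theta$ can be inverted, and this gives the estimate for these components. Then \eqref{bianchi} gives $(\partial_t\pm\partial_\theta)(t\Psi_{\pm2})=O(t^{-2})$, for a suitable orientation. Integrating along the characteristics completes the proof.
\end{proof}

Removing a power of $t$ and using the resulting free wave as asymptotic data is familiar from polarized Gowdy spacetimes \cite{jurke} and from linearized fluid cosmologies \cite{ar}.

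Now let $(q_\epsilon,K_\epsilon)$ be a smooth one-parameter family of $R$-invariant vacuum initial data on $M$ which reduces at $\epsilon=0$ to the data of $\bar g$ at $t=1$. Its linearized curvature $\dot W$ is gauge invariant, because the background is flat, and satisfies $\dv\dot W=0$. Let $\mu$ be the function given by Lemma \ref{asymptotics} and let $\bar\mu$ be its mean with respect to $dA_0$.

\begin{theorem}\label{main}
Let $s>0$ and $\eta>0$. There is a $\delta>0$ with the following property. Suppose that $0<\epsilon<\delta$ and that $g$ is a vacuum metric on $[1,e^{s/\epsilon^2}]\times M$ which induces $(q_\epsilon,K_\epsilon)$ on $\{t=1\}$ and is $\delta$-close to the flat family. Then
\begin{equation}\label{fibre}
\big|\,g(X,X)-1-2\bar\mu\epsilon^2\log t\,\big|\le\eta
\end{equation}
everywhere, and
\begin{equation}\label{lifespan}
2s(\max\mu-\bar\mu)\le1 .
\end{equation}
\end{theorem}

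Thus if $\mu$ is not constant and $s$ violates \eqref{lifespan}, no such metric exists.

\begin{theorem}\label{unstable}
For every background $\bar g$ there are constants $\delta,s>0$ and a smooth family of vacuum data, converging to those of $\bar g$ in $C^\infty$ as $\epsilon\to0$, with the following property. For $0<\epsilon<\delta$ no vacuum metric on $[1,e^{s/\epsilon^2}]\times M$ inducing these data is $\delta$-close to the flat family.
\end{theorem}

\begin{proof}[Proof, given Theorem \ref{main}]
Let $p$ be the real part of a non-zero holomorphic quadratic differential on $(\Sigma,\gamma_0)$. It is transverse and traceless, and it has zeros. The tensor
\[
\sigma_\epsilon=\tfrac13\gamma_0-\tfrac23d\theta^2+\tfrac12\epsilon\omega\cos(\omega\theta)\,p
\]
is transverse and traceless for $q_0=\gamma_0+d\theta^2$. The pair $q_\epsilon=u^4q_0$, $K_\epsilon=u^{-2}\sigma_\epsilon+\frac23u^4q_0$ solves the constraints provided that
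\[
-8\Delta u-2u=|\sigma_\epsilon|^2u^{-7}-\tfrac83u^5 .
\]
At $\epsilon=0$ the function $u=1$ is a solution and the linearized operator is $-8\Delta+16$. The implicit function theorem gives a smooth $R$-invariant family with $u=1+O(\epsilon^2)$.

Since $p$ is transverse and traceless, $tf(t,\theta)p$ solves the linearized vacuum equations whenever $f_{tt}=f_{\theta\theta}$. The linearized data of the family are those of $f=\sin(\omega(t-1))\cos(\omega\theta)$. It follows that
\[
\mu=\tfrac18\av{f_t^2+f_\theta^2}|p|^2=\tfrac1{16}\omega^2|p|^2 ,
\]
which is not constant.
\end{proof}

\section{Approximate plane waves in flat space}\label{waves}

In this section $g_0$ is a constant Lorentz metric on $\mathbb R^3\times S^1$ for which $X$ is spacelike. Constants are uniform for $g_0$ in a compact set.

Let $k$ be a real null covector with $k(X)\ne0$, and let $e^1,e^2$ be orthonormal covectors which are orthogonal to $k$ and annihilate $X$. Let $P(k)$ be the space of complex tensors
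\[
w=\sum a_{AB}(k\wedge e^A)\otimes(k\wedge e^B)
\]
with $a$ symmetric and trace-free. These are the amplitudes of plane wave solutions of $\dv U=0$. For real $a$ they satisfy $Q[w]=|a|^2k^{\otimes4}$.

For any real covector $k$ with $k(X)\neq0$ and any complex Weyl tensor $w$ there are a null covector $k'$ with $k'(X)=k(X)$ and a tensor $w'\in P(k')$ such that
\begin{equation}\label{project}
|k||w-w'|+|k-k'||w'|\le C|k\cdot w| .
\end{equation}
Moreover $|k'|\le C|k|$, $|w'|\le C|w|$, and $k'=k$ if $k$ is null. To see this choose a time axis orthogonal to $X$, write $k=(k_0,\xi)$ and treat the self-dual and anti-self-dual parts of $w$ separately. Decompose each according to the spin $j$ about $\xi$. The evolution equation controls $(k_0\mp\frac j2|\xi|)w_j$, and the constraint controls $|\xi|w_j$ for $|j|\le1$. So $|k||w_j|$ is controlled for all but one component, which has $|j|=2$, and for that one $(|k_0|-|\xi|)w_j$ is controlled. Keep that component and take $k'=(\pm|\xi|,\xi)$ with the sign of $k_0$.

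For a Weyl field $v$ with $\av v=0$ put
\[
\mathsf h[v]=-2\partial_\theta^{-1}v(\cdot,X,\cdot,X).
\]
Let $\Ric^{(2)}(h)$ be the term in $\Ric(g_0+h)$ which is quadratic in $h$.

\begin{lemma}\label{quadratic}
Let $v$ be a compactly supported real Weyl field with $\av v=0$. Up to errors bounded by $C\|v\|_{H^1}\|\dv v\|_{L^2}$, the tensor $\int Q[v]$ lies in the closed convex cone generated by the $k^{\otimes4}$ with $k$ null, and
\[
\int\Ric^{(2)}(\mathsf h[v])=-\int Q[v](\cdot,\cdot,X,X).
\]
\end{lemma}

\begin{proof}
By Plancherel's theorem each of these integrals is the integral over frequencies $k$ of a Hermitian form in $\hat v(k)$. Its coefficients are polynomials of degree at most two in $k$, divided by powers of $k(X)$, and $|k(X)|\ge\omega$. By \eqref{project}, replacing $(k,\hat v)$ with $(k',w')$ costs at most $C|k||\hat v||k\cdot\hat v|$. It therefore suffices to consider plane waves, for which the first statement is clear.

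For a plane wave with phase $u$, the metric $g_0+\mathsf h$ has the Rosen form $-2du\,d\underline u+G_{AB}(u)dx^Adx^B$ with $G=1+\mathsf h$. Its Ricci tensor is
\[
\big(\tfrac14\tr(G^{-1}G')^2-\tfrac12\tr(G^{-1}G'')\big)du^2 .
\]
The mean of the quadratic term is that of $-\frac14|\mathsf h'|^2du^2$. Since $\mathsf h'=-2k(X)a$, this is the second statement.
\end{proof}

The expression $\mathcal B$ in \eqref{compare} satisfies a null condition. \emph{If $v$ and $U$ are plane wave solutions with parallel wave vectors, then $\mathcal B(\mathsf h[v],U)=0$.} Indeed, for any multiple of $\mathsf h[v]$ the perturbed metric has the Rosen form, and $(A^{-1})^*U$ has the form $\sum b_{AB}(u)(du\wedge dx^A)\otimes(du\wedge dx^B)$. In a Rosen metric $\nabla(du\wedge dx^A)$ is a combination of the $du\otimes(du\wedge dx^B)$. The covector $du$ is orthogonal to itself and to the $dx^B$, so such a field has no divergence. Differentiating \eqref{compare} with respect to the amplitude of $\mathsf h$ proves the claim.

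\begin{lemma}\label{cubic}
There is a $c>0$ with the following property. Let $v$ be a compactly supported Weyl field with $\av v=0$, and suppose that for some $\sigma\le1$
\[
\|v\|_{H^3}\le\alpha,\quad\|v\|_{C^3}\le\beta,\quad\|\dv v\|_{L^2}\le\sigma\alpha,\quad\|\dv v\|_{L^\infty}\le\sigma\beta .
\]
Then
\[
\Big|\int\partial_\theta^{-1}v\otimes\mathcal B(\mathsf h[v],\partial_\theta v)\Big|\le C\sigma^c\alpha^2\beta .
\]
\end{lemma}

\begin{proof}
Write the integral as a trilinear form in $v_1,v_2,v_3$, where $v_1$ is the argument of $\mathsf h$ and $v_3$ is the factor outside $\mathcal B$. It is bounded by $C\|v_1\|_{C^1}\|v_2\|_{H^2}\|v_3\|_{L^2}$. Throughout, $v_1$ is measured in the supremum norm relative to $\beta$ and the other factors in $L^2$ relative to $\alpha$. Let $\Lambda$ be large and $r$ small.

First cut off smoothly to frequencies $|k|\le\Lambda$. The relative error is $C\Lambda^{-1}$. Next cut off smoothly to $|g_0(k,k)|\le r^2$. Since $\Box v$ is a combination of derivatives of $\dv v$, the part removed is obtained from $\dv v$ by a multiplier whose kernel has $L^1$ norm at most $(\Lambda/r)^C$. The relative error is $(\Lambda/r)^C\sigma$.

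Fix the frequencies $n_1,n_2,n_3$ in $\theta$. They are non-zero with sum zero, and there are at most $C\Lambda^2$ choices. Write the frequency of $v_i$ as $n_ik_*$ with $k_*(X)=1$, and decompose $v_i$ by a smooth partition of unity into pieces on which $k_*$ lies in a cube of side $r$. The pieces of $v_1$ are uniformly bounded and those of $v_2$ and $v_3$ are square summable.

For each cube which occurs choose a null $k_0$ with $k_0(X)=1$ within distance $\Lambda^Cr$ of it. By Bernstein's inequality, differentiation acts on the corresponding piece as multiplication by $in_ik_0$, up to a relative error $\Lambda^Cr$. By \eqref{project} the piece then takes values in $P(k_0)$, up to a relative error $\Lambda^Cr+(\Lambda/r)^C\sigma$. For $v_2$ these errors are square summable.

A triple of pieces contributes only if it contains three frequencies with sum zero. Let $k_*$ and $k_*'$ be the normalized frequencies of the first two. All three frequencies are almost null, so the inner products of $k_*$ and $k_*'$ with themselves and with each other are $O(r^2)$. The difference $y=k_*-k_*'$ lies in the Lorentzian three-space which annihilates $X$. The projection $k^\top$ of $k_*$ to this space is timelike, with length comparable to one and components bounded by $C\Lambda$. Since $g_0(y,y)$ and $g_0(y,k^\top)$ are $O(r^2)$, it follows that $|y|\le\Lambda^Cr$.

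Thus each piece occurs in at most $\Lambda^C$ contributing triples, and within a triple the same $k_0$ can be used for $v_1$ and $v_2$. By the null condition only the errors remain. After the Cauchy--Schwarz inequality the integral is bounded by
\[
C\big(\Lambda^{-1}+\Lambda^Cr+(\Lambda/r)^C\sigma\big)\alpha^2\beta .
\]
Take $r$ to be a large negative power of $\Lambda$, and $\Lambda$ a small negative power of $\sigma$.
\end{proof}

\section{The averaged metric}\label{average}

The proof of Theorem \ref{main} begins here. Fix $s$ and consider a sequence of metrics as in the theorem, with $\delta\to0$ and $T_*=e^{s/\epsilon^2}$. It suffices to show that the left hand side of \eqref{fibre} tends uniformly to zero and that \eqref{lifespan} holds. The symbol $o(1)$ refers to this sequence and is uniform in time. The positive constants $C$ and $c$ do not depend on the member of the sequence.

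Consecutive models $g_T$ agree up to $O(\delta)$. Hence $\gamma_T$ and $\gamma_0$ are equivalent with constant $CT^{C\delta}$, and the injectivity radius of $T^2\gamma_T$ is at least $cT^{1-C\delta}$. On a fixed time interval $g$ converges to $\bar g$ in $C^{20}$, since this holds on the initial slice and a flat model is determined by one slice.

The field $\epsilon^{-1}W$ solves a linear symmetric hyperbolic system whose coefficients and data converge to those for $\dot W$. By a diagonal argument, and after enlarging $\delta$, there are times $T_0\to\infty$ with $\epsilon^2\log T_0\to0$ such that
\begin{equation}\label{early}
\|g-\bar g\|_{C^2}+\|\epsilon^{-1}W-\dot W\|_{C^2}\le\delta T_0^{-10}\qquad\text{for }t\le T_0^2 .
\end{equation}

\begin{lemma}\label{energy}
On any graph over $M$ in the slab at $T$ which makes a bounded hyperbolic angle with the slices,
\[
\sum_{j\le6}\int|\nabla^jW|^2\le C\epsilon^2T^{C\delta}.
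\]
\end{lemma}

\begin{proof}
Compare $g$ with $g_T$ as in \eqref{compare}. The field $\Psi$ of $A^*W$ satisfies \eqref{bianchi}, with the frame vectors replaced by their images under $A$ and with an additional term of order zero. We have $A-1=O(\delta)$. The derivatives of $A$, the additional coefficient and its derivatives are $O(\delta/T)$.

Commute with up to six spatial derivatives $D_i$, using the equation to eliminate time derivatives. Apart from terms $O(\delta/T)$, the commutators are $[D_1,D_2]=O(T^{-2})$ and $[D_0,D_i]=-t^{-1}D_i$ for $i=1,2$. The last of these is a damping term. In view of \eqref{flatenergy}, the sum of the energies grows across the slab by a factor at most $1+C\delta+C/T$. Passing from $g_T$ to $g_{2T}$ costs a factor of the same kind. Multiplying these factors over dyadic $T$ gives the estimate on the slices. The energy inequality within one slab gives it on the other hypersurfaces.
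\end{proof}

Let $T_1\le T_*$ be the largest time such that
\begin{equation}\label{bootstrap}
\tfrac12\le g(X,X)\le2(1+2\bar\mu s)\qquad\text{for }t\le T_1 .
\end{equation}
By \eqref{early}, $T_1\ge T_0^2$. From now on the region considered is $T_0/4\le t\le T_1$, shortened by bounded factors at its ends when necessary. Since $g(X,X)$ changes by a factor $1+O(\delta)$ on a slab, this shortening will be harmless.

Estimates near a point with $t\sim T$ are written in inertial coordinates for $g_T$ which include $\theta$. By \eqref{close} and the Poincar\'e inequality on the circle, $h=g-\av g$ and its derivatives are $O(\delta/T)$. An $X$-invariant metric can be written as
\begin{equation}\label{kk}
b+\ell^2(d\theta+\mathcal A)^2 ,
\end{equation}
where $b$, $\ell$ and $\mathcal A$ are defined on the base, the quotient by the circle. Put $F=d\mathcal A$. The next lemma is the only place where the reflection symmetry is used.

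\begin{lemma}\label{twist}
For the metric $\av g$ the form $F$ is $O(\delta T^{-3/2})$.
\end{lemma}

\begin{proof}
The metric $g$ embeds in the maximal globally hyperbolic development of its data, to which $R$ extends as an isometry \cite{cbg}. The component $\mathcal M$ of the fixed point set containing $\Sigma\times\{0\}$ is a totally geodesic timelike hypersurface. Its unit normal $\nu$ is parallel along it. By \eqref{early}, $\nu=X/|X|+o(1)$ for $t\le T_0$.

Consider a later point $x\in\mathcal M$ at which $\nu$ and $X/|X|$ differ by at most $1/10$. Pass to the cover $\Sigma\times\mathbb R$, whose deck group has a generator $\mathsf d$ with $R\mathsf dR=\mathsf d^{-1}$. The Christoffel symbols are $O(\delta/T)$, so $\mathsf d^{\pm1}x=\exp_xw_\pm$ with $w_\pm=\pm(2\pi/\omega)X+O(\delta/T)$. Now $R\mathsf dx=\mathsf d^{-1}x$, and $\exp_x$ is injective on the bounded set in question. Hence the differential of $R$, which is the reflection in $\nu^\perp$, maps $w_+$ to $w_-$. This means that $\nu=X/|X|+O(\delta/T)$. By continuity this estimate holds on all of $\mathcal M$ in the region considered.

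Thus $\mathcal M$ is transverse to $X$ and is a graph $\theta=\theta_0$ over the base. Along it $X^\flat/|X|^2=d\theta-d\theta_0+O(\delta/T)$, and therefore $\mathcal A=-d\theta_0+O(\delta/T)$. By Stokes' theorem the mean of $F$ over a coordinate square of side $T^{1/2}$ is $O(\delta T^{-3/2})$. Since $\partial F=O(\delta T^{-2})$, the same bound holds pointwise.
\end{proof}

Next a small change of coordinates is made. The estimates in this paragraph also hold for derivatives up to order ten. Let $\xi=O(\delta/T)$ be the vector field which is dual, with respect to $\av g$, to
\[
-\partial_\theta^{-1}h(X,\cdot)+\tfrac12d\,\partial_\theta^{-2}h(X,X).
\]
Replace $g$ by its pull-back under the time one flow of $\xi$. This adds $2\partial_{(a}\xi_{b)}+O(\delta T^{-2})$ to $g_{ab}$. The average changes by $O(\delta T^{-2})$, Lemma \ref{energy} remains true, and now $h(X,\cdot)=O(\delta T^{-2})$. The coordinate formula for the curvature gives
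\begin{equation}\label{axial}
W=O(\delta T^{-1}),\quad\av W=O(\delta T^{-2}),\quad W(\cdot,X,\cdot,X)=-\tfrac12\partial_\theta^2h+O(\delta T^{-2}).
\end{equation}

The average will also be smoothed, on the scale $L=T^{1/10}$. Cover the base by coordinate patches of size $T^{1/2}$ with bounded overlap, and choose a partition of unity with $\partial^j\chi_i=O(T^{-j/2})$. In each patch let $\psi_i$ be an even bump function of radius $L$ with $\int\psi_i^2=1$. For $X$-invariant $f$ put $\mathcal Sf=\sum\chi_i\,(\psi_i^2\star f)$, where $\star$ is convolution of the components in the coordinates of the patch. The averaged metric is defined to be
\[
g_0=\mathcal S\av g .
\]
Each $g_i=\psi_i^2\star\av g$ differs from $\av g$ by $O(\delta L^2T^{-2})$, and its second and third derivatives are $O(\delta T^{-2})$ and $O(\delta T^{-2}L^{-1})$. Commuting the $\chi_i$ with the linearized curvature operator gives $\Rm(g_0)=\sum\chi_i\Rm(g_i)+O(\delta L^2T^{-5/2})$, and this estimate may be differentiated once. Consequently
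\begin{equation}\label{smooth}
\begin{gathered}
g_0-\av g=O(\delta L^2T^{-2}),\quad\partial^2g_0=O(\delta T^{-2}),\quad\nabla\Rm(g_0)=O(\delta T^{-2}L^{-1}),\\
\Ric(g_0)=\mathcal S\Ric(\av g)+O(\delta T^{-2}L^{-1}).
\end{gathered}
\end{equation}
The first estimate also holds for derivatives. From now on $b$, $\ell$, $F$ and $\Ric$ refer to $g_0$, and $\phi=\log\ell$. The bound in Lemma \ref{twist} remains valid.

Let $U=A^*W$ be the Weyl field for $g_0$ as in \eqref{compare}, and put $V=\partial_\theta^{-1}U$ and $Q=Q[V]$. By \eqref{axial},
\begin{equation}\label{hV}
h=\mathsf h[V]+O(\delta T^{-2}).
\end{equation}
Since $X$ is a Killing field of $g_0$, equation \eqref{compare} gives
\begin{equation}\label{source}
J:=\dv V=\partial_\theta^{-1}\mathcal B(\mathsf h[V],\partial_\theta V)+J' .
\end{equation}
On each circle the $L^2$ norm of $J'$ is at most $CT^{-3/2}$ times that of $|W|_1$. Here \eqref{smooth}, \eqref{hV} and the bound $\av U=O(\delta T^{-2})$ have been used. Pointwise, $V=O(\delta T^{-1})$ and $J=O(\delta T^{-2})$.

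\begin{lemma}\label{effective}
The averaged metric satisfies
\[
\Ric=\mathcal S\av{Q(\cdot,\cdot,X,X)}+O(\delta T^{-2}L^{-1}).
\]
Up to an error of the same size, $\Ric$ lies in the closed convex cone generated by the $k\otimes k$ with $k$ null.
\end{lemma}

\begin{proof}
Expand the vacuum equations about $\av g$ and take the average. The term linear in $h$ drops out, which leaves $\Ric(\av g)=-\av{\Ric^{(2)}(h)}+O(\delta T^{-3})$. Fix a point $x$ and a patch, and freeze $g_0$ at $x$. Let $v$ be the projection of $\psi_i(\cdot-x)V$ onto the Weyl tensors of the frozen metric. Then $\|v\|_{H^1}=O(\delta/T)$ and $\|\dv v\|_{L^2}=O(\delta/(TL))$. Freezing, using \eqref{hV} and moving $\psi_i$ through derivatives all cause errors $O(\delta T^{-2}L^{-1})$. Apply Lemma \ref{quadratic}, sum with the weights $\chi_i(x)$ and use \eqref{smooth}.
\end{proof}

Two foliations of the base are needed. Let $b_\pm=\ell^{\pm2}b$ and follow the $b_\pm$-geodesics normal to $\{t=T_0\}$. Let $\tau_\pm$ be proper time along them, with initial value $T_0$. Let $\kappa_\pm$ be the shape operators of the level sets.

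\begin{lemma}\label{foliation}
The functions $\tau_\pm$ are smooth. The geodesics make a hyperbolic angle $O(\delta)$ with $\partial_t$, and
\[
\tau_\pm=\ell^{\pm1}t\,(1+O(\delta)),\qquad\tau_\pm\kappa_\pm=1+O(\delta),\qquad\nabla\kappa_\pm=O(T^{-1}L^{-1}).
\]
\end{lemma}

\begin{proof}
The curvature of $b_\pm$ is $O(\delta T^{-2})$ and its derivative is $O(\delta T^{-2}L^{-1})$. This follows from \eqref{smooth} and the identity $\nabla^2X=\Rm*X$ for the Killing field. The covariant derivative of the unit normal of the $t$-slices is $(\ell^{\pm1}t)^{-1}$ times the projection onto the slices, up to a relative error $O(\delta)$. So the angle $\zeta$ between a geodesic and this normal satisfies $\ell^{\pm1}t\,\dot\zeta\le-\sinh\zeta+C\delta\cosh\zeta$. Hence $\zeta=O(\delta)$.

Along the geodesic the derivatives of $\tau_\pm$ and of $\ell^{\pm1}t$ agree up to a factor $1+O(\delta)$, and so do their initial values. This gives the first formula. The Riccati equation $\dot\kappa+\kappa^2=O(\delta\tau^{-2})$ gives the second. In particular there are no focal points. On each $t$-slice the normal exponential map is therefore a local diffeomorphism of $\Sigma$ homotopic to the identity, and so a diffeomorphism. Differentiating the Riccati equation tangentially gives
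\[
(\nabla\kappa)^{\cdot}=-(3+O(\delta))\tau^{-1}\nabla\kappa+O(\delta\tau^{-2}L^{-1}),
\]
from which the third formula follows.
\end{proof}

It follows that on a level set of $\tau_\pm$ both $t$ and $\ell$ vary only by a factor $1+O(\delta)$.

\section{Conservation of the wave energy}\label{conserve}

Write $\tau=\tau_-$ and $\kappa=\kappa_-$, and let $dA$ be the area element induced by $b$ on the level sets $\Sigma_\tau$. Let $Y$ be the horizontal lift of $\partial_\tau$. It is orthogonal to $X$ and has the same length $\ell$. From now on $e$ and $e_\perp$ denote the averages over the circle of the quantities defined in Sect.~\ref{prelim}, formed with $V$.

Fix a smooth function $\varphi\ge0$ on $\Sigma$ and extend it from $\{t=T_0\}$ by $X\varphi=Y\varphi=0$. Constants may depend on $\varphi$. By Lemma \ref{foliation}, $|\nabla\varphi|\le C\tau^{-1+C\delta}$.

\begin{lemma}\label{conservation}
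Uniformly in $\tau$,
\[
\int_{\Sigma_\tau}e_\perp\,dA\le C\epsilon^2\tau^{-c},\qquad
\int_{\Sigma_\tau}\varphi e\,dA=\epsilon^2\Big(\int_\Sigma\varphi\mu\,dA_0+o(1)\Big).
\]
\end{lemma}

\begin{proof}
At $\tau=T_0$ we have $V=\epsilon(\dot V+O(T_0^{-2}))$ by \eqref{early}, so both statements hold there by Lemma \ref{asymptotics}. For an $X$-invariant symmetric tensor $Z$ of rank three the divergence theorem gives
\begin{equation}\label{identity}
\frac d{d\tau}\int_{\Sigma_\tau}\av{Q(Y,Z)}\,dA=\int_{\Sigma_\tau}\av{-Q\cdot\nabla Z+Z*V*J}\,\ell^2dA .
\end{equation}

Two estimates are needed. Let $\mathcal R$ be the part of a slab lying between two level sets of $\tau$. If $|Z|\le C$ and $|\nabla Z|\le CT^{-1/2}$, then
\begin{equation}\label{est3}
\Big|\int_{\mathcal R}Z*V*J\Big|\le C\epsilon^2T^{-c}.
\end{equation}
If $\mathcal Z$ is an $X$-invariant tensor of rank four with $|\mathcal Z|\le C$, $|\nabla\mathcal Z|\le CL^{-1}$ and $\mathcal Z(k,k,k,k)\ge0$ for null $k$, then
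\begin{equation}\label{est2}
\int_{\mathcal R}Q\cdot\mathcal Z\ge-C\epsilon^2T^{1-c}.
\end{equation}

To prove these, cover the base by boxes of side $L'=T^{1/20}$. Take cutoffs $\psi$ with $\sum\psi^3=1$ for \eqref{est3} and with $\sum\psi^2=1$ for \eqref{est2}. In each box freeze the coefficients and let $v$ be the projection of $\psi V$ onto the Weyl tensors of the frozen metric. The hypotheses of Lemma \ref{cubic} hold with $\sigma=C/L'$ and $\beta=C\delta/T$, where $\alpha$ is a constant times the $H^3$ norm of $W$ over the box. By Lemma \ref{energy}, $\sum\alpha^2\le C\epsilon^2T^{1+C\delta}$. Freezing and commuting with $\psi$ cause relative errors $O(T^{-1/20})$.

Now \eqref{est3} follows from \eqref{source} and Lemma \ref{cubic}, after moving $\partial_\theta^{-1}$ onto the other factor. The term $J'$ contributes $O(\epsilon^2T^{-1/2+C\delta})$. Similarly \eqref{est2} follows from Lemma \ref{quadratic}. The boxes which meet the boundary of $\mathcal R$ lie in layers of thickness $CL'$. By Lemma \ref{energy} they carry only $CL'\epsilon^2T^{C\delta}$ of the sum $\sum\alpha^2$, and their contribution is estimated directly. In all cases the factor $T^{C\delta}$ is absorbed by reducing $c$.

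From \eqref{kk},
\begin{equation}\label{deform}
\tfrac12\mathcal L_Yg_0=(Y\phi)g_0+b(\kappa\cdot,\cdot)+O(|F|).
\end{equation}
The first term drops out of \eqref{identity} because $Q$ is trace-free. The last is $O(T^{-3/2})$ and contributes errors no larger than those in \eqref{est3} and \eqref{est2}.

Take for $Z$ the symmetrization of $\tau(Y\otimes Y\otimes Y-Y\otimes X\otimes X)$, so that $\av{Q(Y,Z)}=\tau e_\perp$. Let $k$ be null, with inner products $k_Y$ and $k_X$ with $Y$ and $X$, and let $k_\perp$ be its part orthogonal to both. Omitting the term in $F$, the value of $-Q\cdot\nabla Z$ for $Q=k^{\otimes4}$ is
\[
\ell^{-2}k_Y^2(k_Y^2-k_X^2)-\tau(3k_Y^2-k_X^2)\,b(\kappa k_\perp,k_\perp).
\]
Now $|k_\perp|^2=\ell^{-2}(k_Y^2-k_X^2)$ and $\tau\kappa\ge1-C\delta$, so this expression is non-positive. By Lemma \ref{foliation} its coefficients have the regularity required in \eqref{est2}. Applying \eqref{est2}, and \eqref{est3} with $Z/T$, and summing over dyadic slabs gives
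\[
\tau\int_{\Sigma_\tau}e_\perp\,dA\le T_0\int_{\Sigma_{T_0}}e_\perp\,dA+C\epsilon^2\tau^{1-c}.
\]
This is the first assertion.

Next take $Z=\varphi\,Y\otimes Y\otimes Y$. The gradient of $\varphi$ is orthogonal to $X$ and $Y$. So by \eqref{null} and \eqref{deform},
\[
|\av{Q\cdot\nabla Z}|\le C\tau^{-1+C\delta}\sqrt{ee_\perp}+C\tau^{-3/2}e .
\]
By the first assertion and Lemma \ref{energy}, the integral of this over $\Sigma_\tau$ is $O(\epsilon^2\tau^{-1-c})$. Together with \eqref{est3}, this shows that $\int\varphi e\,dA$ differs from its initial value by $O(\epsilon^2T_0^{-c})$.
\end{proof}

\section{Expansion of the fibres and focusing}\label{focus}

Let $\mathcal R$ be the part of a slab in the base lying between two level sets of $\tau_+$ or $\tau_-$. Let $w$ be a function with $|w|\le C$ and $|\nabla w|\le CT^{-1/2}$. Then
\begin{equation}\label{sources}
\int_{\mathcal R}w\Ric(X,X)\,d\tau\,dA=\int_{\mathcal R}we\,d\tau\,dA+O(\delta T^{1-c}),
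\end{equation}
and the same holds with $\Ric(Y,Y)$ on the left. To see this use Lemma \ref{effective}. Since $Q=O(\delta T^{-2})$ and $L\ll T^{1/2}$, the smoothing can be removed at the cost of the stated error. The remaining difference is bounded by the integral of $e_\perp$, by \eqref{null}, and is covered by Lemma \ref{conservation}.

Write $\tilde\tau=\tau_+$, and let $d\tilde A$ be the area element induced by $b_+$ on its level sets. Put $H=Y\log dA=\tr\kappa+2Y\phi$. The usual Kaluza--Klein formulae give, up to terms $O(|F|^2)=O(\delta t^{-3})$,
\begin{align}
\Box_{b_+}\phi&=-\ell^{-4}\Ric(X,X),\label{dilaton}\\
\Ric(b_+)&=2\,d\phi\otimes d\phi+\Ric+\ell^{-2}\Ric(X,X)\,b,\label{einstein}\\
YH&=-\tfrac12H^2+2H\,Y\phi-|\mathring\kappa|^2-\Ric(Y,Y)-\Ric(X,X).\label{ray}
\end{align}
In \eqref{einstein} the tensor $\Ric$ is evaluated on horizontal vectors. In \eqref{ray}, $\mathring\kappa$ is the trace-free part of $\kappa$, and the equation is the mean of the Raychaudhuri equations for the null directions $Y\pm X$.

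The length of the fibres is determined first, using a comparison of areas of the kind employed in \cite{anderson,lott}. Put $z=\tilde\tau\tr\kappa_+-2$ and $dm=\tilde\tau^{-2}d\tilde A$, so that $\tilde\tau\partial_{\tilde\tau}dm=z\,dm$. If $\Ric=k\otimes k$ with $k$ null, then the right hand side of \eqref{einstein} is non-negative on timelike vectors. Hence Lemma \ref{effective} and the Raychaudhuri equation for $b_+$ give
\[
\tilde\tau\partial_{\tilde\tau}z\le-z+C\delta\tilde\tau^{-c}.
\]
It follows that $z\le C\delta(\tilde\tau/T_0)^{-c}$. On the other hand Lemma \ref{foliation} shows that the total mass of $dm$ is $|\Sigma|+O(\delta)$ at all times, because every $\gamma_T$ has area $|\Sigma|$. The space-time integrals of $z$ and of its positive part are therefore both $O(\delta)$, and so
\begin{equation}\label{area}
\iint|z|\,dm\,\frac{d\tilde\tau}{\tilde\tau}=O(\delta).
\end{equation}

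Integrate \eqref{dilaton} between the initial surface and a level set of $\tilde\tau$. The volume element of $b_+$ is $\ell^4d\tau\,dA$, and on the level set $\tau=\ell^{-2}\tilde\tau(1+O(\delta))$. Using \eqref{sources}, Lemma \ref{conservation} with $\varphi=1$ and the positivity of $e$, we obtain
\[
\int\partial_{\tilde\tau}\phi\,d\tilde A=\epsilon^2\big(|\Sigma|\bar\mu\ell^{-2}+o(1)\big)\tilde\tau+O\big(\delta\tilde\tau(\tilde\tau/T_0)^{-c}\big).
\]
Here $\ell$ may be evaluated at any point of the level set.

Let $y(\tilde\tau)=|\Sigma|^{-1}\int\phi\,dm$, so that $\phi=y+O(\delta)$ on the level set. We have
\[
|\Sigma|\frac{dy}{d\tilde\tau}=\frac1{\tilde\tau^2}\int\partial_{\tilde\tau}\phi\,d\tilde A+\frac1{\tilde\tau}\int\phi z\,dm .
\]
By \eqref{bootstrap} and \eqref{area}, the time integral of the last term is $O(\delta)$. Since $\epsilon^2\log\tilde\tau$ is bounded,
\[
y(\tilde\tau)=\bar\mu\epsilon^2\int_{T_0}^{\tilde\tau}e^{-2y(r)}\frac{dr}r+o(1).
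\]
Gronwall's inequality in the variable $\epsilon^2\log\tilde\tau$ now gives
\begin{equation}\label{length}
\ell^2=1+2\bar\mu\epsilon^2\log t+o(1).
\end{equation}
This extends to $t\le T_1$, with $g(X,X)$ in place of $\ell^2$, by \eqref{early} and the slow variation of $g(X,X)$. It is a strict improvement of \eqref{bootstrap}. Hence $T_1=T_*$, and \eqref{fibre} is proved.

It remains to consider the focusing. By \eqref{ray},
\[
Y(\ell^{-4}H^2dA)=-2\ell^{-4}H\big(|\mathring\kappa|^2+\Ric(Y,Y)+\Ric(X,X)+O(\delta\tau^{-3})\big)dA .
\]
Lemma \ref{foliation} gives $\tau H=2+O(\delta)$, and Lemma \ref{effective} gives $\Ric(Y,Y)+\Ric(X,X)\ge-C\delta\tau^{-2-c}$. Therefore
\[
\frac d{d\tau}\int\varphi\ell^{-4}H^2dA\le-\frac{4-C\delta}\tau\int\varphi\ell^{-4}\big(\Ric(Y,Y)+\Ric(X,X)\big)dA+C\delta\tau^{-1-c}.
\]
The integral on the left is non-negative, and its initial value is $4\int\varphi\,dA_0+o(1)$. Integrate in $\tau$, applying \eqref{sources} in each slab with $w=\varphi\ell^{-4}T/\tau$. Then insert Lemma \ref{conservation} and \eqref{length}. In the limit along the sequence the result is
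\[
\int_\Sigma\varphi\,dA_0\ \ge\ 2\int_\Sigma\varphi\mu\,dA_0\int_0^s\frac{dr}{(1+2\bar\mu r)^2}=\frac{2s}{1+2\bar\mu s}\int_\Sigma\varphi\mu\,dA_0 .
\]
This holds for every smooth $\varphi\ge0$. Concentrating $\varphi$ near a maximum point of $\mu$ gives $2s\max\mu\le1+2\bar\mu s$, which is \eqref{lifespan}. The proof of Theorem \ref{main}, and with it that of Theorem \ref{unstable}, is complete.

The argument gives an upper bound for the time during which a solution can stay close to the flat family. It does not give a matching lower bound, and it does not show that singularities form. The last computation suggests that the waves gather near the fibres over the maxima of $\mu$. Whether the rescaled geometry nevertheless converges in a topology weaker than that of \eqref{close} is left open.

\begin{thebibliography}{99}

\bibitem{ar} P. T. Allen and A. D. Rendall, Asymptotics of linearized cosmological perturbations. J. Hyperbolic Differ. Equ. 7 (2010), 255--277.

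\bibitem{anderson} M. T. Anderson, On long-time evolution in general relativity and geometrization of 3-manifolds. Commun. Math. Phys. 222 (2001), 533--567.

\bibitem{am} L. Andersson and V. Moncrief, Einstein spaces as attractors for the Einstein flow. J. Differential Geom. 89 (2011), 1--47.

\bibitem{burnett} G. A. Burnett, The high-frequency limit in general relativity. J. Math. Phys. 30 (1989), 90--96.

\bibitem{cb69} Y. Choquet-Bruhat, Construction de solutions radiatives approch\'ees des \'equations d'Einstein. Commun. Math. Phys. 12 (1969), 16--35.

\bibitem{cb} Y. Choquet-Bruhat, Future complete Einsteinian space times with U(1) symmetry, the unpolarized case. arXiv:gr-qc/0305060.

\bibitem{cbg} Y. Choquet-Bruhat and R. Geroch, Global aspects of the Cauchy problem in general relativity. Commun. Math. Phys. 14 (1969), 329--335.

\bibitem{cbm} Y. Choquet-Bruhat and V. Moncrief, Future global in time Einsteinian spacetimes with U(1) isometry group. Ann. Henri Poincar\'e 2 (2001), 1007--1064.

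\bibitem{ck} D. Christodoulou and S. Klainerman, The global nonlinear stability of the Minkowski space. Princeton University Press, 1993.

\bibitem{fm} A. E. Fischer and V. Moncrief, The reduced Einstein equations and the conformal volume collapse of 3-manifolds. Class. Quantum Grav. 18 (2001), 4493--4515.

\bibitem{gw} S. R. Green and R. M. Wald, New framework for analyzing the effects of small scale inhomogeneities in cosmology. Phys. Rev. D 83 (2011), 084020.

\bibitem{gt} A. Guerra and R. Teixeira da Costa, Oscillations in wave map systems and homogenization of the Einstein equations in symmetry. arXiv:2107.00942.

\bibitem{hl1} C. Huneau and J. Luk, Trilinear compensated compactness and Burnett's conjecture in general relativity. arXiv:1907.10743.

\bibitem{hl2} C. Huneau and J. Luk, Burnett's conjecture in generalized wave coordinates. arXiv:2403.03470.

\bibitem{hsw} C. Huneau, A. Stingo and Z. Wyatt, The global stability of the Kaluza--Klein spacetime. arXiv:2307.15267.

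\bibitem{isaacson} R. A. Isaacson, Gravitational radiation in the limit of high frequency II. Phys. Rev. 166 (1968), 1272--1280.

\bibitem{jurke} T. Jurke, On future asymptotics of polarized Gowdy $T^3$-models. Class. Quantum Grav. 20 (2003), 173--191.

\bibitem{lott} J. Lott, Collapsing in the Einstein flow. arXiv:1701.05150.

\bibitem{ringstrom} H. Ringstr\"om, Future asymptotic expansions of Bianchi VIII vacuum metrics. arXiv:gr-qc/0301101.

\bibitem{tanimoto} M. Tanimoto, Linear perturbations of spatially locally homogeneous spacetimes. arXiv:gr-qc/0306087.

\bibitem{tmy} M. Tanimoto, V. Moncrief and K. Yasuno, Perturbations of spatially closed Bianchi III spacetimes. arXiv:gr-qc/0210078.

\bibitem{tep} R. C. Tolman, P. Ehrenfest and B. Podolsky, On the gravitational field produced by light. Phys. Rev. 37 (1931), 602--615.

\end{thebibliography}

\end{document}
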